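\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ft}{\mathfrak{t}}
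\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\El}{\mathcal{E}ll}
\newcommand{\Ell}{\mathrm{Ell}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\git}{/\!\!/}
\newcommand{\Mapss}{\underline{\mathrm{Map}}^0(E,X)^{ss}}

\begin{document}

\title[Elliptic Cohomology and Intersection Cohomology]{Equivariant Elliptic Cohomology and Intersection Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a decomposition theorem for the equivariant elliptic cohomology of a smooth quotient stack with a good moduli space, and vanishing theorems for its twists. For moduli of vector bundles on a curve and of quiver representations, we deduce that the elliptic cohomology of the stack, at a distinguished level, is the intersection cohomology of the singular moduli space. In particular, Donaldson--Thomas invariants of symmetric quivers count theta functions.
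\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we compute the twisted equivariant elliptic cohomology of a large class of Artin stacks in terms of intersection cohomology. Fix a complex elliptic curve $E$, and let a connected reductive group $G$ act on a smooth quasi-projective variety $Y$. The equivariant elliptic cohomology of $Y$ is a $\bZ_2$-graded coherent sheaf $\El_G(Y)$ on a projective variety $E_G$. Twisting by a line bundle $L$, the \emph{level}, gives vector spaces
$$
\Ell^i_G(Y;L)=H^i(E_G,\El_G(Y)\otimes L).
$$
They are finite dimensional even when the stabilizers have positive dimension, in contrast with equivariant cohomology and K-theory. If $Y$ is a point they are spaces of theta functions, and if $[Y/G]$ is a variety they give its cohomology. We describe what happens in between.

Here is a sample result. Let $M(r,n)$ be the moduli space of semistable bundles of rank $r$ and degree $n$ on a curve of genus $g\geq 2$, and let $Y$ parametrize such bundles together with a basis of one fiber. In this case $E_G=\Sym^rE$. Let $\delta$ be the line bundle on $\Sym^r E$ whose pullback to $E^r$ is given by the sum of the diagonals, let $\sigma:\Sym^rE\to E$ be the sum map, and let $z$ be a line bundle of exact order $r$ on $E$. We will show that, for all $r$ and $n$,
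$$
H^0\big(\Sym^rE,\ \El_{\GL_r}(Y)\otimes\delta^{g-1}\otimes\sigma^*z\big)\ \cong\ \IH^*(M(r,n)).
$$
The left side depends only on the equivariant homotopy type of $Y$. Its definition involves no stratification, perversity or resolution of singularities.

\subsection*{\emph{Elliptic cohomology of stacks}}
The sheaf $\El_G(Y)$ was constructed by Grojnowski \cite{Gr} and axiomatized by Ginzburg--Kapranov--Vasserot \cite{GKV}. Levels were present from the start, and relate the theory to loop groups \cite{An,Ga}. Sibilla and Tomasini \cite{ST} recovered $\El_G(Y)$ from derived algebraic geometry. They define \emph{elliptic Hochschild homology} through functions on a stack of quasi-constant maps out of $E$, and identify its periodic version with Grojnowski's sheaf. Bouaziz and Khan \cite{BK} have extended this construction to general one-dimensional groups and base rings. A basic problem, stressed in \cite{ST}, is to understand the classes of this theory geometrically. Our results give an answer for the twisted theory of many stacks with a good moduli space: the classes correspond to intersection cycles on the moduli space and its strata, with coefficients in theta functions.

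The closest earlier result on the elliptic side is Okounkov's construction of nonabelian stable envelopes \cite{Ok}, which builds on \cite{AO} and compares a stack with an open substack. We borrow from it the idea of using a degree zero twist, the \emph{K\"ahler parameter}, to kill unwanted contributions. Here we use it to compare a stack with its singular moduli space.

\subsection*{\emph{Intersection cohomology of moduli spaces}}
The ordinary cohomology of a moduli stack is related to intersection cohomology by the cohomological integrality theorems of Efimov \cite{Ef}, Meinhardt--Reineke \cite{MR}, Mozgovoy--Reineke \cite{MoR} and Davison--Meinhardt \cite{DM}. These were extended to general groups by Hennecart \cite{He} and by Bu--Davison--Ib\'a\~nez N\'u\~nez--Kinjo--P\u adurariu \cite{BDIKP}. In these theorems intersection cohomology is a finite piece of an infinite dimensional space, cut out by a perverse truncation. In K-theory, P\u adurariu and Toda \cite{PT} cut it out by imposing weight conditions on complexes. We will see that in elliptic cohomology, at the right level, no truncation is needed. From this circle of ideas our proofs use only Kinjo's purity theorem \cite{Ki}.

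\subsection*{\emph{The critical level}}
Let $T\subset G$ be a maximal torus. A level $L$ determines a quadratic form $\tau_L$ on the cocharacters of $T$. Suppose that $Y$ has a good quotient $\pi:Y\to M$. We call $L$ \emph{supercritical} if
\begin{equation}\label{eq:crit}
2\tau_L(\lambda)>\tr(\lambda^2|T_yY)-\tr(\lambda^2|\fg)
\end{equation}
whenever a nontrivial cocharacter $\lambda$ fixes a point $y$ with closed orbit. Here $\tr(\lambda^2|V)$ is the sum of the squares of the weights of $\lambda$ on $V$. We call $L$ \emph{critical} if equality always holds. The pair $(y,\lambda)$ defines a family of maps $E\to[Y/G]$ parametrized by $\mathrm{Pic}^0(E)$, and the right side of \eqref{eq:crit} is the degree of the canonical bundle of the derived mapping stack on this family. So a critical level is, in this numerical sense, a square root of the canonical bundle.

\subsection*{\emph{Main theorems}}
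Our first result holds for every smooth $Y$ with a good quotient. To a point $m\in M$, with closed orbit $G/H$ above it, we attach an ideal $\cJ_m\subset\El_T(G/H)$. It consists of the classes supported on the nullcone of the normal slice.

\begin{mainthm}[Theorem \ref{thm:decomp}]\label{A}
The sheaf $\El_T(Y)$ has a finite filtration, stable under the Weyl group, with associated graded
$$
\bigoplus_S \IH^*(\overline S,\cJ_S).
$$
The sum runs over the Luna strata $S$ of $M$, and $\cJ_S$ is a local system of coherent sheaves with general fiber $\cJ_m$.
\end{mainthm}

Following \cite{BDIKP}, we say that $Y$ is \emph{orthogonal} if, for every $y$ with closed orbit, $T_yY$ has a nondegenerate quadratic form invariant under the stabilizer. Stacks of semistable $G$-bundles on curves of positive genus are examples, for every $G$.

\begin{mainthm}[Theorem \ref{thm:super}]\label{B}
Let $Y$ be orthogonal and let $L$ be supercritical. Then $\Ell^i_G(Y;L)=0$ for $i>0$, and
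$$
\Ell^0_G(Y;L)\cong\bigoplus_S\IH^*(\overline S,\Theta_S),
$$
where the fiber of the local system $\Theta_S$ at a general point $m$ is the space of Weyl invariant sections of $\cJ_m\otimes L$.
\end{mainthm}

These sections are the theta functions of the stabilizer which are divisible by the Euler class of a real form of the slice. The proof uses a Kodaira vanishing theorem for the equivariant elliptic cohomology of an arbitrary closed manifold, Theorem \ref{thm:kodaira}. The tangent term in \eqref{eq:crit} is half of the one which that theorem requires for the underlying real manifold.

At the critical level all the singular strata can be made to disappear. Let $[Y/G]$ be the stack of semistable vector bundles of given rank and degree on a curve, or of semistable representations of a quiver for a generic stability. In Section \ref{sec:critical} we write down a critical level $L_b$ and twists $U_z$ of degree zero. We call $z$ \emph{nonresonant} if it satisfies an explicit condition, which can always be met.

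\begin{mainthm}[Theorem \ref{thm:critical}]\label{C}
Let $L=L_b\otimes U_z$ with $z$ nonresonant. If stable objects exist, then
$$
\Ell^0_G(Y;L)\cong\Ell^1_G(Y;L)\cong\IH^*(M)
$$
and the other groups vanish. If there are no stable objects, all the groups vanish.
\end{mainthm}

The two copies come from the scalar automorphisms, which contribute a factor $H^*(E,\cO_E)$. There is a version with vanishing cycles, which computes the BPS cohomology of a quiver with potential (Corollary \ref{cor:bps}). For a symmetric quiver the theorem says that the numerical Donaldson--Thomas invariants are dimensions of spaces of theta functions (Corollary \ref{cor:dt}). The factor $1/n^2$ in Reineke's formula for them becomes the inverse of the order of $E[n]$.

Finally, we obtain a description of intersection cohomology by coherent sheaves on the mapping stack of \cite{ST}.

\begin{mainthm}[Theorem \ref{thm:HH}]\label{D}
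Let $X=[Y/G]$ and $L$ be as in Theorem \ref{C}, for a quiver without oriented cycles, and assume that stable objects exist. Let $p:\Mapss\to E_G$ be the stack of semistable quasi-constant maps. Then
$$
H^i(\Mapss,p^*L)\cong\IH^*(M)\qquad(i=0,1),
$$
and the cohomology vanishes in all other degrees.
\end{mainthm}

The main difficulty in the proofs is that the integrality isomorphisms are not linear over $H^*(BG)$, so they cannot be glued over $E_G$. We glue instead a sheaf of flat modules over the Ext-algebra of the simple perverse sheaves involved. The radical filtration of this algebra is compatible with the gluing, and its graded pieces can be computed in a normal slice. The use of Ext-algebras follows \cite[Chapter 8]{CG}, and the description of multiplicities through the map from costalk to stalk follows \cite{dCM}.

\begin{remark}
We work with complex coefficients throughout. We do not construct field-theoretic or categorical cocycles, and we treat non-periodic elliptic Hochschild homology only in the setting of Theorem \ref{D}.
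\end{remark}

\section{Preliminaries}

Varieties are defined over $\bC$, and cohomology has complex coefficients. We fix a connected reductive group $G$, a maximal torus $T$ with Weyl group $W$, and a maximal compact subgroup $K$ such that $T\cap K$ is a maximal torus of $K$. We do not distinguish a closed subgroup of $T$ from its compact form. We normalize $\IC(S,\cL)$ so that it is generically equal to $\cL$ in degree zero.

\subsection{Grojnowski's sheaf}
We recall the construction from \cite{Gr}; see also \cite{Ro,Ga}. Set $E_T=E\otimes\Hom(\bG_m,T)$, and let $q:E_T\to E_G=E_T/W$ be the quotient map. A character $w$ of $T$ induces a map $w:E_T\to E$. For $x\in E_T$, let $T(x)\subset T$ be the common kernel of the characters with $w(x)=0$. For a closed subgroup $D\subset T$, set $E_D=\{x: T(x)\subset D\}$.

Let $Z$ be a $T$-space with finitely many stabilizers and the equivariant homotopy type of a finite complex. Write $Z^x$ for the fixed locus of $T(x)$. We identify a small ball $U_x\subset E_T$ around $x$ with a ball in $\ft$. If $U_x$ is small enough and $x'=x+\xi\in U_x$, then $Z^{x'}$ is the locus in $Z^x$ fixed by $\xi$. In particular $\xi$ lies in the Lie algebra $\fs$ of the largest subtorus $T'$ acting trivially on $Z^{x'}$. One sets
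$$
\El_T(Z)|_{U_x}=H_T^*(Z^x)\otimes_{\bC[\ft]}\cO_{U_x}.
$$
Near $x'$, this chart is identified with the chart at $x'$ by composing two maps:
\begin{itemize}
\item[(G1)] the restriction $H^*_T(Z^x)\to H^*_T(Z^{x'})$, which is invertible near $\xi$ by the localization theorem;
\item[(G2)] translation by $\xi$, that is, the pullback $H^*_T(Z^{x'})\to\bC[\fs]\otimes H^*_T(Z^{x'})$ along the multiplication $T'\times T\to T$, followed by evaluation at $\xi$.
\end{itemize}
The result is a $\bZ_2$-graded coherent sheaf of algebras. It extends to a cohomology theory on pairs, and $\El_T(T/D)=\cO_{E_D}$.

If $K$ acts on $Z$, then $\El_T(Z)$ is $W$-equivariant, and $\El_G(Z)=(q_*\El_T(Z))^W$. For a smooth quasi-projective $G$-variety these are the homotopy sheaves of elliptic periodic cyclic homology, by \cite[Theorems G and H]{ST}.

Let $G^x$ be the identity component of the centralizer of $T(x)$, and let $K^x=G^x\cap K$. The Weyl group $W^x$ of $G^x$ is generated by the reflections $s_\alpha$ with $\alpha(x)=0$. For a $K$-space, and likewise for a pair,
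\begin{equation}\label{eq:basechange}
H_T^*(Z^x)=H^*_{K^x}(Z^x)\otimes_{\bC[\ft]^{W^x}}\bC[\ft].
\end{equation}

\subsection{Levels}
For a nontrivial character $w$, let $D_w\subset E_T$ be the divisor $w^{-1}(0)$.

\begin{definition}
A \emph{level} is a $W$-equivariant line bundle $L$ on $E_T$ such that
\begin{enumerate}
\item $L$ is numerically equivalent to a rational combination $\sum c_wD_w$;
\item for each root $\alpha$, the reflection $s_\alpha$ acts trivially on $L|_{D_\alpha}$.
\end{enumerate}
We set $\tau_L=\sum c_ww^2$.
\end{definition}

Thus $\tau_L(\lambda)$ is the degree of the pullback of $L$ along $\lambda:E\to E_T$. If $T'$ is a subtorus, $L$ is ample on the translates of $E_{T'}$ exactly when $\tau_L$ is positive on the nontrivial cocharacters of $T'$. Condition (2) holds for pullbacks from $E_G$. If $G$ is a product of general linear groups then $W^x$ is the full stabilizer of $x$, so every level descends to $E_G$, and we use the same letter for its descent. For a $W$-equivariant coherent sheaf $\cF$ we write
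$$
H^i_W(\cF)=H^i(E_T,\cF)^W=H^i(E_G,(q_*\cF)^W),
$$
and we set $\Ell_G^i(Z;L)=H^i_W(\El_T(Z)\otimes L)$.

Let $\Delta=\sum_{\alpha>0}D_\alpha$. The group $W$ acts on $\cO(\Delta)$ through its action on meromorphic functions.

\begin{lemma}\label{lem:shift}
Let $\cF=\El_T(Z,Z')$ for a pair of $K$-spaces, and let $L$ satisfy (2). Then $H^i_W(\cF\otimes L)\cong H^i_W(\cF\otimes L(\Delta))$ for all $i$.
\end{lemma}
\begin{proof}
Near $x$ the bundle $L$ has a $W^x$-invariant generator, and $\Delta$ is cut out by the product $\varrho$ of the positive roots of $G^x$. Anti-invariant functions are divisible by $\varrho$, so $\cO$ and $\varrho^{-1}\cO$ have the same $W^x$-invariants. By \eqref{eq:basechange}, the map $\cF\otimes L\to\cF\otimes L(\Delta)$ is an isomorphism on the $W^x$-invariants of the stalks at $x$. It is therefore an isomorphism on the invariants of the full stabilizer of $x$, that is, after applying $(q_*-)^W$.
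\end{proof}

\subsection{Good quotients}\label{sec:good}
Let $Y$ be a smooth quasi-projective $G$-variety with a good quotient $\pi:Y\to M$. This means that $\pi$ is affine and invariant, and that $\cO_M=(\pi_*\cO_Y)^G$. Let $y$ be a point of the closed orbit over $m\in M$, and let $H$ be its stabilizer. Write the normal space to the orbit as $N\oplus N'$, where $H$ acts trivially on $N'$ and $N^H=0$. Let $N_0\subset N$ be the nullcone, and set
$$
Z_m=G\times_HN,\qquad Z_m^0=G\times_HN_0 .
$$
We will use the following three results.
\begin{enumerate}
\item \cite{Lu1} \'Etale locally on $M$ near $m$, the map $\pi$ is equivariantly isomorphic to $Z_m\times N'\to N\git H\times N'$. The loci $\{0\}\times N'$ glue to a finite stratification of $M$. We call its connected strata the \emph{Luna strata}.
\item \cite{Lu2} If $D\subset G$ is a reductive subgroup, the map $Y^D\git N_G(D)\to M$ is finite. Since $G^x$ has finite index in $N_G(T(x))$, the map $Y^x\git G^x\to M$ is finite.
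\item \cite[Theorem 5.1 and Corollary A.2]{Ki} Let $h$ be the map from a smooth stack of finite type with affine diagonal to its good moduli space. Then $Rh_*\mathbb Q$ underlies a pure Hodge complex, and so is a direct sum of shifts of semisimple perverse sheaves. Moreover $Rh_*$ commutes with vanishing cycles.
\end{enumerate}

\section{A vanishing theorem for manifolds}

In this section we prove a purely topological vanishing theorem. The filtration in the proof goes back to Duflot \cite{Du}.

\begin{theorem}\label{thm:kodaira}
Let $P$ be a closed $K$-manifold, $V$ a real $K$-vector bundle on $P$, and $L$ a level. Assume that
$$
2\tau_L(\lambda)>\tr\big(\lambda^2|(T_pP\oplus V_p)\otimes_\bR\bC\big)-\tr(\lambda^2|\fg)
$$
whenever a nontrivial cocharacter $\lambda$ fixes a point $p\in P$. Then
$$
H^i_W\big(\El_T(V,V\smallsetminus P)\otimes L\big)=0\qquad\text{for }i>0.
$$
\end{theorem}

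\begin{proof}
For a vector bundle $V$ over a space $F$, write $\cT(F,V)=\El_T(V,V\smallsetminus F)$. By Lemma \ref{lem:shift} it is enough to show that $\cT(P,V)\otimes L(\Delta)$ has no higher cohomology on $E_T$. The quadratic form of $L(\Delta)$ is $\tau'(\lambda)=\tau_L(\lambda)+\frac12\tr(\lambda^2|\fg)$.

For each subtorus $T'$, consider the submanifold of points of $P$ whose stabilizer in $T$ has identity component $T'$. Let $F_1,\dots,F_n$ be the connected components of all these submanifolds, ordered so that $\dim T'$ does not decrease. Then $P_j=F_1\cup\dots\cup F_j$ is open in $P$, and $F_j$ is closed in $P_j$. Fix $F=F_j$, with subtorus $T'$ and normal bundle $\nu$. The weights of $T'$ on $\nu$ are nonzero. There is a long exact sequence
$$
\cdots\to\cT(F,\nu\oplus V)\to\cT(P_j,V)\to\cT(P_{j-1},V)\to\cdots
$$

We claim that the first map is injective. Work in the chart at $x$, and compose with restriction to $F$. By the Thom isomorphism, the composite is multiplication by the Euler class of $\nu^x$ on $H_T^*(F^x;o)$, where $o$ is the orientation system of $V^x$. Choose a splitting $T=T'\times T''$, so that this module is $H^*(BT')\otimes H^*_{T''}(F^x;o)$. On each component of $F^x$, the term of the Euler class of highest degree in $H^*(BT')$ is a product of nonzero weights. Hence the Euler class acts injectively, which proves the claim. It follows that $\cT(P,V)$ is an iterated extension of the sheaves $\cT(F,\nu\oplus V)$.

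Split $\nu\oplus V=V'\oplus V''$ over $F$, where $V''$ is the part fixed by $T'$. A generic cocharacter of $T'$ gives $V'$ a $T$-invariant complex structure. Let $w_1,\dots,w_k$ be the weights of $T'$ on $V'$. Consider the line bundles on translates of $E_{T'}$ whose numerical class is that of $-\sum D_{w_i}$. A nonzero map between two of them is an isomorphism. So their iterated extensions form a subcategory $\mathcal C$ of coherent sheaves which is closed under kernels, cokernels and extensions.

The pair formed by the disk and sphere bundles of $V''$ is equivalent to a finite $T$-complex whose stabilizers $D$ all have identity component $T'$. A cell with stabilizer $D$, lying over $p\in F$, contributes to $\cT(F,\nu\oplus V)$ the sheaf $\cT(T/D,T\times_DV'_p)$. In the chart at $x\in E_D$, this is the ideal of $\cO_{E_D}$ generated by the product of the characters $w$ of $V'_p$ with $w(x)=0$. So it is the line bundle $\cO_{E_D}(-\sum_wD_w)$, which belongs to $\mathcal C$. The long exact sequences of the cell attachments show that $\cT(F,\nu\oplus V)$ belongs to $\mathcal C$.

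The hypothesis says that $\tau'-\sum w_i^2$ is positive definite on the cocharacters of $T'$. Hence $\cT(F,\nu\oplus V)\otimes L(\Delta)$ is an iterated extension of ample line bundles on abelian varieties, and has no higher cohomology.
\end{proof}

\begin{remark}
The strict inequality is needed, both here and in Theorem \ref{B}. Take $P$ to be a point and $L=\cO(-\Delta)$, linearized with a twist by the sign character. By Lemma \ref{lem:shift}, $H^i_W(L)$ is the sign part of $H^i(E_T,\cO)$. It is nonzero for $i=\dim T$.
\end{remark}

\section{The decomposition theorem}

In this section $\pi:Y\to M$ is as in Section \ref{sec:good}. We lift Grojnowski's construction to complexes on $M$, and deduce Theorem \ref{A}. For $x\in E_T$, let $\cK_x$ be the derived pushforward of the constant sheaf along $[Y^x/T]\to M$. There are only finitely many different loci $Y^x$.

\begin{lemma}\label{lem:finite}
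Each $\cK_x$ is a direct sum of shifts of simple perverse sheaves, bounded below and finite in each perverse degree. Only finitely many isomorphism classes of simple perverse sheaves occur. If $F$ is a bounded constructible complex, then $\Ext^*(F,\cK_x)$ is a finitely generated $\bC[\ft]$-module.
\end{lemma}
\begin{proof}
Factor the map as
$$
[Y^x/T]\to[Y^x/G^x]\to Y^x\git G^x\to M .
$$
By Leray--Hirsch, the first map sends the constant sheaf to a finite sum of shifts of the constant sheaf. The first assertion then follows from (2) and (3) of Section \ref{sec:good}.

Choose subtori $1=T_0\subset\dots\subset T_r=T$ with $\dim T_j=j$, and let $\cK^{(j)}$ be the pushforward of the constant sheaf from $[Y^x/T_j]$. These complexes are bounded below, $\cK^{(0)}$ is bounded, and there are Gysin triangles
$$
\cK^{(j)}[-2]\to\cK^{(j)}\to\cK^{(j-1)} .
$$
By induction on $j$ and on the perverse degree, every simple constituent of $\cK_x$ is a constituent of $\cK^{(0)}$. The same triangles and the graded Nakayama lemma give the finite generation.
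\end{proof}

List the simple perverse sheaves which occur as $I_s=\IC(S_s,\cL_s)[\dim S_s]$. Set
$$
I=\bigoplus_sI_s,\qquad A=\Ext^*(I,I).
$$
The algebra $A$ is finite dimensional and non-negatively graded, and $A^0=\prod_s\bC$. So its radical is $\mathfrak r=A^{>0}$. Let $\bC_s$ be the simple left $A$-module attached to $s$, placed in degree $-\dim S_s$.

Let $\mathcal S$ be the full subcategory of $D^+(M)$ formed by the direct sums of shifts of the $I_s$ which are bounded below and finite in each perverse degree.

\begin{definition}
A \emph{coefficient functor} is a linear functor $\Phi$ from $\mathcal S$ to graded vector spaces which commutes with shifts and with these direct sums, and such that $\Phi(I)$ is finite dimensional.
\end{definition}

Examples are the cohomology of $M$, stalks, costalks, and vanishing cycle cohomology. The space $\Phi(I)$ is a left $A$-module.

\begin{proposition}\label{prop:N}
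There is a $W$-equivariant coherent sheaf $\cN$ of right $A$-modules on $E_T$, flat over $A$, with the following property. For every coefficient functor $\Phi$, the sheaf
$$
\El_T(Y;\Phi):=\cN\otimes_A\Phi(I)
$$
is glued from the charts $\Phi(\cK_x)\otimes_{\bC[\ft]}\cO_{U_x}$ by the maps (G1) and (G2). In particular, for $\Phi=H^*(M,-)$ it is $\El_T(Y)$.
\end{proposition}
\begin{proof}
For $\cK\in\mathcal S$, the right $A$-module $\Ext^*(I,\cK)$ is projective, and the natural map
\begin{equation}\label{eq:yoneda}
\Ext^*(I,\cK)\otimes_A\Phi(I)\to\Phi(\cK)
\end{equation}
is an isomorphism. Indeed both statements are clear for $\cK=I$, and they pass to summands, shifts and sums.

The maps (G1) and (G2) are defined by pullback along morphisms of stacks over $M$. So they come from morphisms
$$
\cK_x\to\cK_{x'}\qquad\text{and}\qquad\cK_{x'}\to\bC[\fs]\otimes\cK_{x'}
$$
in $\mathcal S$. Therefore they make sense for every coefficient functor, they commute with \eqref{eq:yoneda}, and they satisfy the same composition identities as in cohomology.

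It remains to see that (G1) is invertible near $\xi$ for the functor $\Ext^*(I,-)$. The vector field $\xi$ has no zeros on $Y^x\smallsetminus Y^{x'}$. So some homogeneous $f\in\bC[\ft]$ with $f(\xi)\neq0$ vanishes in $H_T^*(Y^x\smallsetminus Y^{x'})$. Then $f$ acts by zero on the constant sheaf of this open substack, on its extension by zero, and on the pushforward of the latter to $M$. That pushforward is the fiber of $\cK_x\to\cK_{x'}$, which gives the invertibility.

We can now glue the sheaves $\Ext^*(I,\cK_x)\otimes_{\bC[\ft]}\cO_{U_x}$ to a sheaf $\cN$. It is coherent by Lemma \ref{lem:finite}. It is flat over $A$ because $\cO_{U_x}$ is flat over $\bC[\ft]$. The action of $N_G(T)$ on $Y$ is an action over $M$, and makes $\cN$ equivariant for $W$.
\end{proof}

\begin{definition}
For $m\in M$, let $\cJ_m$ be the image of the map
$$
\El_T(Z_m,Z_m\smallsetminus Z_m^0)\to\El_T(Z_m)=\El_T(G/H).
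$$
Set $\cM_s=\cN\otimes_A\bC_s$. For a Luna stratum $S$, set
$$
\cJ_S=\bigoplus_{S_s=\overline S}\cM_s\otimes\cL_s,\qquad
\IH^*(\overline S,\cJ_S)=\bigoplus_{S_s=\overline S}\cM_s\otimes\IH^*(\overline S,\cL_s).
$$
\end{definition}

\begin{theorem}\label{thm:decomp}
\begin{enumerate}
\item For every coefficient functor $\Phi$, the sheaf $\El_T(Y;\Phi)$ has a finite $W$-equivariant filtration with associated graded
$$
\bigoplus_s\cM_s\otimes\Phi(\IC(S_s,\cL_s)).
$$
\item Each $S_s$ is the closure of a Luna stratum.
\item If $m$ is a general point of a Luna stratum $S$, the fiber of $\cJ_S$ at $m$ is $W$-equivariantly isomorphic to $\cJ_m$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Filter $\Phi(I)$ by the submodules $\mathfrak r^k\Phi(I)$. The associated graded is $\bigoplus_s\bC_s\otimes\Phi(\IC(S_s,\cL_s))$. Now apply the exact functor $\cN\otimes_A-$.

(2) Let $m$ be a general point of $S_s$. Near $m$, the variety $S_s$ lies in a single Luna stratum. By the slice theorem, each $\cK_x$ is pulled back from $N\git H$ in an analytic neighborhood of $m$. The same is then true of its summand $I_s$. So $S_s$ contains the germ of the stratum $\{0\}\times N'$.

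(3) Let $i:S\to M$ be the inclusion, and consider the map of coefficient functors
$$
\Phi_!=H^*(i^!-)_m\longrightarrow\Phi_*=H^*(i^*-)_m .
$$
If $S_s$ does not contain $S$, both functors vanish on $I_s$. If $S_s$ strictly contains $\overline S$, then $\Phi_!(I_s)$ lies in degrees $>-\dim S$ and $\Phi_*(I_s)$ lies in degrees $<-\dim S$, so the map is zero. If $S_s=\overline S$, the map is the identity of $\cL_{s,m}[\dim S]$. So the image of $\Phi_!(I)\to\Phi_*(I)$ lies in a single degree, and is the semisimple module $\bigoplus_{S_s=\overline S}\bC_s\otimes\cL_{s,m}$. By flatness, the fiber of $\cJ_S$ at $m$ is the image of
$$
\El_T(Y;\Phi_!)\to\El_T(Y;\Phi_*).
$$
Apply the slice theorem again. Scaling on $N$ contracts $N\git H$ to its vertex, so
$$
\Phi_*(\cK_x)=H_T^*(Z_m^x),\qquad\Phi_!(\cK_x)=H_T^*(Z_m^x,Z_m^x\smallsetminus Z_m^0),
$$
compatibly with (G1) and (G2). Hence the image is $\cJ_m$.
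\end{proof}

\section{The local model}

We now assume that $Y$ is orthogonal. We compute the ideals $\cJ_m$ and prove Theorem \ref{B}.

Choose $y$ in the closed orbit over $m$ so that $H\cap K$ is a maximal compact subgroup of $H$. The representations $T_yY$, $\fg$ and $\mathrm{Lie}\,H$ of $H$ are orthogonal, and therefore so is $N$. Hence $N$ has a real form $N_\bR$ which is stable under $H\cap K$. Set
$$
P=K/(H\cap K),\qquad V=K\times_{H\cap K}N_\bR .
$$
The inclusions $P\subset G/H\subset Z_m$ are $K$-equivariant homotopy equivalences \cite{Mo}. So we may regard $\cJ_m$ as an ideal of $\El_T(P)$.

\begin{proposition}\label{prop:local}
The ideal $\cJ_m$ is the image of the map
$$
\epsilon:\El_T(V,V\smallsetminus P)\to\El_T(P).
$$
It is $W$-equivariantly isomorphic to a direct summand of $\El_T(V,V\smallsetminus P)$.
\end{proposition}
\begin{proof}
An invariant inner product on $N_\bR$ extends to an $H$-invariant quadratic form on $N$, so $N_\bR\cap N_0=0$. We get a map of pairs $(V,V\smallsetminus P)\to(Z_m,Z_m\smallsetminus Z_m^0)$, which shows that $\cJ_m\subset\mathrm{im}\,\epsilon$.

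We check the opposite inclusion in the chart at $x$, one component of $P^x$ at a time. After moving $y$ by an element of $K$, we may assume that the component contains $y$. The group $H'=H\cap G^x$ is stable under the Cartan involution, so it is reductive with maximal compact subgroup $H'\cap K$. Comparing tangent spaces shows that the corresponding components of $Z_m^x$ and $V^x$ are
$$
G^x\times_{H'}N^x\qquad\text{and}\qquad K^x\times_{H'\cap K}N_\bR^x .
$$
By \eqref{eq:basechange}, our maps are obtained by flat base change from
\begin{equation}\label{eq:two}
H^*_{H'}(N^x,N^x\smallsetminus N_0)\to H^*_{H'\cap K}(N^x_\bR,N_\bR^x\smallsetminus0)\to H^*(BH').
\end{equation}
We claim that the second map is either zero or injective, and has the same image as the composite. Both properties pass to invariants under a finite group, so we may assume that $H'$ is connected. The second map is then multiplication by the Euler class $e\in H^*(BH')$ of $N^x_\bR$.

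Let $T'$ be a maximal torus of $H'$, with Weyl group $W'$. If $T'$ fixes a nonzero vector of $N^x$, then $e=0$ and the claim is clear. Otherwise, a generic cocharacter of $T'$ splits $N^x$ as $N^+\oplus N^-$ according to the sign of the weights. Up to sign, $e$ is the product of the weights of $N^-$, and in particular it is nonzero. The subspace $N^+$ lies in $N_0$, and is stable under the Borel subgroup $B\subset H'$ defined by the cocharacter. So the proper map $H'\times_BN^+\to N^x$ lands in $N_0$. Pushing forward a class $f\in H^*(BT')$ along it gives a class supported on $N_0$. By the localization formula its image in $H^*(BH')$ is
$$
\pm\sum_{w\in W'}w\left(\frac{f\,e}{\varrho}\right),
$$
where $\varrho$ is the product of the positive roots of $H'$. For $f=\varrho$ we get $\pm|W'|\,e$. This proves the claim, and hence $\cJ_m=\mathrm{im}\,\epsilon$.

The claim also shows that, in the chart at $x$, the kernel of $\epsilon$ is the image of an idempotent in $H^0(P^x)$. These idempotents are local even sections of $\El_T(P)$, so their actions commute on overlaps. Commuting projectors with the same image are equal. Hence the projectors glue to a global one, which is $W$-equivariant for the same reason. Its kernel maps isomorphically onto $\cJ_m$.
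\end{proof}

For a level $L$ and a Luna stratum $S$, define a local system on a dense open subset of $S$ by
$$
\Theta_S=\bigoplus_{S_s=\overline S}H^0_W(\cM_s\otimes L)\otimes\cL_s .
$$
By Theorem \ref{thm:decomp}, its general fiber is $H^0_W(\cJ_m\otimes L)$.

\begin{theorem}\label{thm:super}
Let $Y$ be orthogonal and let $L$ be supercritical. Then $\Ell^i_G(Y;L)=0$ for $i>0$, and
$$
\Ell^0_G(Y;L)\cong\bigoplus_S\IH^*(\overline S,\Theta_S).
$$
\end{theorem}
\begin{proof}
A point $p\in P$ lies on a closed orbit in $Y$, and $(T_pP\oplus V_p)\otimes_\bR\bC$ differs from $T_pY$ by a trivial representation of the stabilizer. So \eqref{eq:crit} gives the hypothesis of Theorem \ref{thm:kodaira}. By Proposition \ref{prop:local}, $H^i_W(\cJ_m\otimes L)=0$ for all $m$ and all $i>0$. Each $\cM_s$ is a summand of some $\cJ_m$, so the same vanishing holds for $\cM_s$. The theorem follows from Theorem \ref{thm:decomp}(1).
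\end{proof}

\begin{example}\label{ex:bun}
Let $X$ be the stack of semistable $G$-bundles of a given topological type on a smooth projective curve of genus $g\geq1$, and let $M$ be its moduli space. Let $Y\to X$ be the $G$-torsor of trivializations of the fiber at a fixed point. An automorphism of a semistable bundle is determined by its action on one fiber, so $Y$ is a smooth algebraic space. It is cohomologically affine over $M$, hence affine over $M$ \cite{Al}, and $Y\to M$ is a good quotient.

At a polystable bundle with automorphism group $H$, the $H$-isotypic pieces of the adjoint bundle have degree zero. Riemann--Roch then gives $T_yY\cong\fg^{\oplus g}$ as a representation of $H$. So $Y$ is orthogonal. If $G$ is simple and simply connected, with dual Coxeter number $h^\vee$, Theorem \ref{thm:super} applies to the $k$-th power of the Looijenga line bundle for all $k>(g-1)h^\vee$.
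\end{example}

\section{The critical level}\label{sec:critical}

In this section we prove Theorem \ref{C}. We first isolate the properties of moduli of bundles and of quiver representations that the proof needs.

\subsection{Linear quotients}
Let $Q_0$ be a finite set, let $d\in\mathbb N^{Q_0}$ be nonzero, and let $G=\prod_i\GL(d_i)$ with its diagonal torus $T$. Let $b$ be an integral symmetric bilinear form on $\bZ^{Q_0}$.

\begin{definition}\label{def:linear}
Let $Y\to M$ be as in Section \ref{sec:good}, with $Y$ connected and the scalars $\bG_m\subset G$ acting trivially. We say that $Y$ is \emph{linear of type $b$} if every closed orbit has the following form. There are nonzero vectors $e_a\in\mathbb N^{Q_0}$ and decompositions
$$
\bC^{d_i}=\bigoplus_a\bC^{m_a}\otimes\bC^{e_{a,i}}
$$
such that the stabilizer is $H=\prod_a\GL(m_a)$, and the normal space to the orbit is
$$
\bigoplus_{a,a'}\Hom(\bC^{m_a},\bC^{m_{a'}})^{\oplus(b(e_a,e_{a'})+\delta_{aa'})}.
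$$
The orbit is \emph{stable} if $H=\bG_m$.
\end{definition}

Such a $Y$ is orthogonal. In the examples below the closed orbits are the polystable objects $\bigoplus F_a^{m_a}$, and the normal space is their group of self-extensions.

\begin{example}\label{ex:linear}
(1) The variety of framed semistable vector bundles of Example \ref{ex:bun} is linear of type $b(r,r')=(g-1)rr'$.

(2) Let $Q$ be a quiver with vertex set $Q_0$ and Euler form $\chi$, and let $\theta:\bZ^{Q_0}\to\bZ$ be a stability with $\theta(d)=0$. Call $\theta$ \emph{generic} if $\chi$ is symmetric on the vectors $0\leq e\leq d$ with $\theta(e)=0$. Then $-\chi$ is symmetric on the saturation of their span, and extends from there to a symmetric form $b$ on $\bZ^{Q_0}$. The semistable locus in the space of representations of dimension $d$ is linear of type $b$. For a symmetric quiver every $\theta$ is generic, including $\theta=0$.
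\end{example}

Write the coordinates of $E_T$ as $x_k$, and let $i(k)\in Q_0$ be the vertex to which $x_k$ belongs. Let $\Delta_{kl}=\{x_k=x_l\}$, and let $(b_{ij})$ be the matrix of $b$. Set
$$
L_b=\cO\Big(\sum_{k<l}b_{i(k)i(l)}\Delta_{kl}\Big).
$$
We twist the natural action of $W=\prod\mathfrak S_{d_i}$ by the character $\prod\mathrm{sgn}_i^{b_{ii}}$. This makes $L_b$ a level. For $z=(z_i)\in\mathrm{Pic}^0(E)^{Q_0}$ and $e\in\bZ^{Q_0}$, set
$$
U_z=\boxtimes_k\,z_{i(k)},\qquad z(e)=\bigotimes_iz_i^{e_i}.
$$

\begin{definition}
The parameter $z$ is \emph{nonresonant} if $z(d)$ is trivial and $z(e)$ is nontrivial for every $0\leq e\leq d$ other than $0$ and $d$.
\end{definition}

Nonresonant parameters exist, because the group $\bZ^{Q_0}/\bZ d$ embeds in $\mathrm{Pic}^0(E)$. If $Q_0$ has one element, the condition says that $z$ has exact order $d$. For the rest of the paper $z$ is nonresonant and $L=L_b\otimes U_z$.

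\subsection{The contribution of a stratum}
Fix $m\in M$. We may assume that the decompositions in Definition \ref{def:linear} are compatible with the standard bases. Then $T_H=T\cap H$ is a maximal torus of $H$. Let $W_H$ be its Weyl group, and let $\iota:E_H=E_{T_H}/W_H\to E_G$ be the natural finite map.

\begin{lemma}\label{lem:orbit}
Restriction to $T/T_H\subset G/H$ induces an isomorphism $\El_G(G/H)\cong\iota_*\cO_{E_H}$.
\end{lemma}
\begin{proof}
The character group of $T(x)$ is the subgroup of $E$ generated by the coordinates of $x$. So the weight decomposition for $T(x)$ is a grading of the spaces $\bC^{d_i}$ by $E$, and $G^x$ is the group preserving this grading. The components of $(G/H)^x$ correspond to the isomorphism classes of $E$-gradings of the spaces $\bC^{m_a}$ which induce the given class. These are the points $u$ of $\iota^{-1}(q(x))$, and the component attached to $u$ is isomorphic to $G^x/H^u$. By \eqref{eq:basechange}, the stalk of $\El_G(G/H)$ at $q(x)$ is
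$$
\bigoplus_uH^*(BH^u)\otimes_{H^*(BG^x)}\cO_{E_G,q(x)}=\bigoplus_u\cO_{E_H,u}.
$$
Restriction to $T/T_H$ is given by the inclusions $H^*(BH^u)\subset H^*(BT_H)$. So it identifies this stalk with the $W_H$-invariant functions on $E_{T_H}$ near the preimage of $q(x)$.
\end{proof}

\begin{proposition}\label{prop:acyclic}
If $m$ is not stable, then $H^*_W(\cJ_m\otimes L)=0$. If $m$ is stable, then $(q_*(\cJ_m\otimes L))^W$ is a trivial line bundle on the diagonal curve $E\subset E_G$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:orbit}, $(q_*\cJ_m)^W=\iota_*J$ for an ideal $J\subset\cO_{E_H}$. By Proposition \ref{prop:local} and \eqref{eq:two}, $J$ is generated at $u$ by the Euler class of $N_\bR^u$. If $T_H$ fixes a nonzero vector of $N$ then $J=0$, and there is nothing to prove. Otherwise $J$ is invertible.

Let $u_1,\dots,u_k$ be the coordinates of $E_{T_H}$. Let $a(j)$ be the index of the factor of $H$ to which $u_j$ belongs, and set $e(j)=e_{a(j)}$, so that $\sum_je(j)=d$. Reading off the weights of $N$, we find that the pullback of $J$ to $E_{T_H}$ is
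$$
\cO\Big(-\sum_{j<j'}\big(b(e(j),e(j'))+\delta_{a(j)a(j')}\big)\Delta_{jj'}\Big).
$$
Each coordinate of $E_T$ restricts to one of the $u_j$, and $\cO(\Delta_{kl})$ is the pullback of $\cO_E(0)$ along $x_k-x_l$. So the restriction of $L$ to $E_{T_H}$ is
$$
\cO\Big(\sum_{j<j'}b(e(j),e(j'))\Delta_{jj'}\Big)\otimes\boxtimes_j\,z(e(j)).
$$
In particular $L$ is critical. The pullback of $J\otimes\iota^*L$ is $\cO(-\Delta_H)\otimes\boxtimes_jz(e(j))$, where $\Delta_H$ is the divisor $\Delta$ for the group $H$. By Lemma \ref{lem:shift}, applied to $H$ acting on a point, $H^*(E_H,J\otimes\iota^*L)$ is a direct summand of
$$
\bigotimes_jH^*(E,z(e(j))).
$$
If $m$ is not stable then $k\geq2$. So $z(e(1))$ is a nontrivial line bundle of degree zero, and this space vanishes. If $m$ is stable then $E_H=E$, $J=\cO_E$, and $\iota^*L\cong z(d)$ is trivial.
\end{proof}

\subsection{The main theorem}
The stable points form an open Luna stratum of the irreducible variety $M$. Suppose that it is not empty. Over this stratum the cohomology sheaf $\mathcal H^0(\cK_0)$ is constant of rank one, so $\IC_M$ is a summand of $\cK_0$. Choose a projection $\rho:\cK_0\to\IC_M$ onto it. Choose also a trivialization of $L$ near $0\in E_T$.

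A section of $\El_T(Y;\Phi)\otimes L$ has a Taylor expansion at $0$, which lies in the completion of $\Phi(\cK_0)$ with respect to degree. Since $\Phi(\IC_M)$ is finite dimensional, $\Phi(\rho)$ extends to this completion. We obtain a map
\begin{equation}\label{eq:taylor}
H^0_W(\El_T(Y;\Phi)\otimes L)\longrightarrow\Phi(\IC_M).
\end{equation}

\begin{theorem}\label{thm:critical}
Let $Y$ be linear of type $b$, let $L=L_b\otimes U_z$ with $z$ nonresonant, and let $\Phi$ be a coefficient functor. If there is a stable orbit, then \eqref{eq:taylor} is an isomorphism, and
$$
H^i_W(\El_T(Y;\Phi)\otimes L)\cong\Phi(\IC_M)\otimes H^i(E,\cO_E)
$$
for all $i$. If there is no stable orbit, these groups all vanish.
\end{theorem}
\begin{proof}
For a finite dimensional graded left $A$-module $B$, set
$$
h^i(B)=H^i_W((\cN\otimes_AB)\otimes L).
$$
These functors take short exact sequences to long exact sequences. By Theorem \ref{thm:decomp} and Proposition \ref{prop:acyclic}, $h^*(\bC_s)=0$ unless the general point of $S_s$ is stable. This settles the case without stable orbits.

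Assume now that there is a stable orbit, and let $m$ be a general point of $M$. The same two results give
\begin{equation}\label{eq:open}
\bigoplus_{S_s=M}h^*(\bC_s)\otimes\cL_{s,m}=H^*_W(\cJ_m\otimes L)=H^*(E,\cO_E).
\end{equation}
The line bundle $\cO_E$ is indecomposable, so exactly one index $s_0$ contributes. A nonzero section of $\cO_E$ does not vanish at the origin. So the Taylor expansion of a generator of $H^0_W(\cJ_m\otimes L)$ has a nonzero component in $H^0_T(G/H)=\mathcal H^0(\cK_0)_m$. This line is the stalk of the summand $\IC_M$. Hence $I_{s_0}=\IC_M[\dim M]$.

Next we show that the connecting maps from $h^0$ to $h^1$ vanish. Let $\overline T=T/\bG_m$, and let $r:E_T\to E_{\overline T}$ be the projection. The scalars act trivially on $Y$, so $\cN=r^*\overline\cN$, where $\overline\cN$ is the sheaf of Proposition \ref{prop:N} for the group $G/\bG_m$. Since $z(d)$ is trivial, $L$ is trivial on the fibers of $r$. So $L=r^*\overline L$ for the $W$-equivariant line bundle $\overline L=r_*L$. The sum map $E_T\to E$ is $W$-invariant, and is an isogeny on each fiber of $r$, up to translation. Pullback along it therefore gives a $W$-equivariant isomorphism $Rr_*\cO\cong\cO\otimes H^*(E,\cO_E)$. Hence
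$$
h^i(B)=\bar h^i(B)\oplus\bar h^{i-1}(B),\qquad\text{where}\quad
\bar h^i(B)=H^i\big(E_{\overline T},(\overline\cN\otimes_AB)\otimes\overline L\big)^W .
$$
By \eqref{eq:open}, the only nonzero group among the $\bar h^i(\bC_s)$ is $\bar h^0(\bC_{s_0})=\bC$. By induction on length, $\bar h^i=0$ for all $i>0$. Thus $h^0\cong h^1\cong\bar h^0$ is an exact functor, and $h^i=0$ for $i\geq2$.

Taylor expansion followed by $\rho$ defines a natural transformation
$$
h^0(B)\to\Ext^*(I,\IC_M)\otimes_AB
$$
between exact functors. Both sides vanish on $\bC_s$ for $s\neq s_0$. On $\bC_{s_0}$ it is a map between lines, and we saw above that it is nonzero. So it is an isomorphism for every $B$. Take $B=\Phi(I)$ and use \eqref{eq:yoneda}.
\end{proof}

Theorem \ref{C} is the case $\Phi=H^*(M,-)$. The formula at the start of the introduction is its application to Example \ref{ex:linear}(1).

\subsection{Donaldson--Thomas invariants}
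Let $f$ be a regular function on $M$, for instance the trace of a potential on a quiver, and take $\Phi=H^*(M,\varphi_f-)$. By Section \ref{sec:good}(3) and the factorization in Lemma \ref{lem:finite}, $\Phi(\cK_x)$ is the $T$-equivariant vanishing cycle cohomology of $f\circ\pi$ on $Y^x$. So $\El_T(Y;\Phi)$ is Grojnowski's construction applied to critical cohomology. We denote it by $\El_T(Y,f)$.

\begin{corollary}\label{cor:bps}
If there is a stable orbit, then $H^0_W(\El_T(Y,f)\otimes L)\cong H^*(M,\varphi_f\IC_M)$. \qed
\end{corollary}

For a quiver with potential the right side is, up to a shift, the BPS cohomology of \cite{DM}.

Now let $Q$ be a symmetric quiver and $\theta=0$. Then $Y$ is a vector space, so $\El_G(Y)=\cO_{E_G}$. By \cite{MR}, the numerical Donaldson--Thomas invariant $\mathrm{DT}_d$, normalized to be non-negative, equals $\dim\IH^*(M)$ if a simple representation of dimension $d$ exists, and is zero otherwise.

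\begin{corollary}\label{cor:dt}
For every symmetric quiver, every $d$ and every nonresonant $z$,
$$
\mathrm{DT}_d=\dim H^0\Big(\prod_i\Sym^{d_i}E,\ L_{-\chi}\otimes U_z\Big). \qed
$$
\end{corollary}

\begin{example}
Take one vertex with $m\geq1$ loops, and $d=n$. Then $\Sym^nE$ is the quotient of $E\times\mathbb P^{n-1}$ by $E[n]$. The bundle $L_b$ is invariant under translations, and restricts to $\cO((m-1)n)$ on $\mathbb P^{n-1}$, because the discriminant has degree $2n$. So $\mathrm{DT}_n$ is the multiplicity in $H^0(\mathbb P^{n-1},\cO((m-1)n))$ of the character of $E[n]$ given by the Weil pairing with $z$.

A translation of order $k$ lifts to an operator on $\bC^n$ whose eigenvalues are the $k$-th roots of unity, each with multiplicity $n/k$. It acts on the fiber of $L_b$ at a reduced invariant divisor by the sign $(-1)^{(m-1)(n-n/k)}$. These two facts determine its trace. The sum of our character over the elements of order $k$ is the M\"obius function $\mu(k)$. Hence
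$$
\mathrm{DT}_n=\frac1{n^2}\sum_{k|n}\mu(k)(-1)^{(m-1)(n-n/k)}\binom{mn/k-1}{n/k-1}.
$$
This is Reineke's formula \cite{Re}, which gives an independent check on Theorem \ref{thm:critical}.
\end{example}

\section{Elliptic Hochschild homology}

We conclude by proving Theorem \ref{D}. Let $Q$ be a quiver without oriented cycles, and let $X=[Y/G]$ be the stack of semistable representations of dimension $d$ for a generic stability $\theta$. The moduli space $M$ is projective. Let $\Mapss$ be the derived stack of quasi-constant maps from $E$ to $X$ whose underlying $G$-bundle is semistable, and let $p$ be its map to $E_G$. The complex $Rp_*\cO$ is the intrinsic elliptic Hochschild homology of \cite[Section 7]{ST}.

We need the following standard fact.

\begin{lemma}\label{lem:hodge}
Let $X'=[Y^x/G^x]$. Then $H^j(X',\Lambda^k\bL_{X'})=0$ for $j\neq k$. The rings $\bigoplus_kH^k(X',\Lambda^k\bL_{X'})$ and $H^*(X')$ are the same quotient of $H^*(BG^x)$.
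\end{lemma}
\begin{proof}
The stack $X'$ is empty or a product of stacks of semistable representations of $Q$. So it is enough to treat $X$, for any stability. Add $n$ framing vectors at each vertex. This gives a vector bundle over $X$ on whose fibers the scalar automorphisms act with weight one. Its total space therefore has the same Hodge cohomology as $X$, and also the same singular cohomology. It contains a smooth projective moduli space of framed representations as an open substack \cite{ER}, and the codimension of the complement tends to infinity with $n$. So in any given range of degrees both cohomologies of $X$ are those of a smooth projective variety. The map $H^*(BG)\to H^*(X)$ is surjective by Kirwan's argument \cite{Kir}, and the lemma follows from the Hodge decomposition.
\end{proof}

\begin{theorem}\label{thm:HH}
There is an isomorphism $Rp_*\cO\cong\El_G(Y)$, with the right side placed in degree zero. Consequently, if stable representations of dimension $d$ exist, then
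$$
H^i(\Mapss,p^*L)\cong\IH^*(M)\otimes H^i(E,\cO_E).
$$
\end{theorem}
\begin{proof}
For a smooth curve $C$, let $\mathfrak X_C$ be the derived stack of representations of $Q$ in torsion sheaves on $C$, of lengths $d_i$, whose global sections form a semistable representation. Taking supports maps $\mathfrak X_C$ to $\prod_i\Sym^{d_i}C$. For $C=\mathbb A^1$ it is the shifted tangent stack $T_X[-1]$, whose functions are $\bigoplus_kR\Gamma(X,\Lambda^k\bL_X)[k]$.

The Fourier--Mukai transform identifies families of torsion sheaves on $E$ with families of semistable bundles of degree zero. A fiber of the bundle is the space of sections of the torsion sheaf, twisted by a line bundle which can be trivialized near the support. So $\mathfrak X_E$ is the stack of maps $E\to X$ whose underlying bundles are semistable of degree zero. Every such map deforms to a constant one: scale the action of a local coordinate at each point of the support to zero, and then move the support to the origin. Hence $\mathfrak X_E=\Mapss$.

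Let $\widehat\cO$ be the completed local ring of $E_G$ at $q(x)$. The base change of $\mathfrak X_E$ to $\widehat\cO$ depends only on the formal neighborhood in $E$ of the coordinates of $x$. The representations it classifies split as direct sums over these points. The invariant differential gives a formal coordinate at each of them. This identifies the base change with that of $T_{X'}[-1]$, where $X'=[Y^x/G^x]$, along $\bC[\ft]^{W^x}\to\widehat\cO$. By flat base change,
$$
R^jp_*\cO\otimes\widehat\cO\cong\Big(\bigoplus_kH^{k+j}(X',\Lambda^k\bL_{X'})\Big)\otimes_{\bC[\ft]^{W^x}}\widehat\cO .
$$
By Lemma \ref{lem:hodge} this vanishes for $j\neq0$. For $j=0$ it is the same quotient of $\widehat\cO$ as $\El_G(Y)\otimes\widehat\cO$. By faithful flatness, the unit maps from $\cO_{E_G}$ to $p_*\cO$ and to $\El_G(Y)$ are surjective with the same kernel. This proves the first statement. The second follows from the projection formula and Theorem \ref{thm:critical}.
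\end{proof}

\end{document}
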